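\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dimH}{\dim_{\mathrm H}}
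\newcommand{\diag}{\operatorname{diag}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[A zero--full law for counterexamples to ULC]{A zero--full law for counterexamples to the\\ uniform Littlewood conjecture along sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q_m\nearrow+\infty$ be an arbitrary sequence. We prove that the set of real pairs $(x,y)$ with
\[
\liminf_{m\to+\infty}Q_m\cdot\min_{1\le q\le Q_m}\la qx\ra\la qy\ra>0
\]
is hyperplane absolute winning if the integers $\lfloor\log_2Q_m\rfloor$ form a finite union of lacunary sequences, and has Hausdorff dimension zero otherwise. This is the sharp form of a theorem of Neckrasov, Wu and Yang, and it solves their problem on the dimension of these sets. In particular, the dimension is zero whenever $\log Q_{m+1}/\log Q_m\to1$. Moreover, a single set of dimension zero contains all the sets of the second kind.
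\end{abstract}

\maketitle

\section{Introduction}

\subsection{The uniform Littlewood conjecture along a sequence}
We write $\la x\ra$ for the distance from $x\in\RR$ to $\ZZ$. All logarithms are to base $2$. Littlewood's conjecture predicts that the set
\[
E':=\Big\{(x,y)\in\RR^2:\liminf_{q\to+\infty}q\la qx\ra\la qy\ra>0\Big\}
\]
is empty. Einsiedler, Katok and Lindenstrauss \cite{EKL06} proved that $\dimH E'=0$.

Bandi, Fregoli and Kleinbock \cite{BFK25} asked whether the quantity
\[
F_Q(x,y):=Q\cdot\min_{1\le q\le Q}\la qx\ra\la qy\ra
\]
always tends to $0$ as $Q\to+\infty$. They showed that the set $E$ of counterexamples is Lebesgue null. Schleischitz \cite{Sch26} discovered that $E$ is nonempty, and even residual; see also Moshchevitin \cite{Mos26}. Shulga \cite{Shu26} obtained $\dimH E\ge3/2$, and Neckrasov, Wu and Yang \cite{NWY26} proved that $E$ is \emph{hyperplane absolute winning} (HAW). In the other direction, Mirzadeh \cite{Mir26} showed that each set $\{\limsup_QF_Q\ge\eta\}$ with $\eta>0$ has dimension less than $2$.

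In the strongest form of the winning theorem, the scales $Q$ are prescribed. Throughout, $\bQ=(Q_m)_{m\ge0}$ is a strictly increasing real sequence with $Q_0>1$ and $Q_m\to+\infty$, and
\[
E_{\bQ}:=\Big\{(x,y)\in\RR^2:\liminf_{m\to+\infty}F_{Q_m}(x,y)>0\Big\}.
\]
One always has $E'\subseteq E_\bQ\subseteq E$.

\begin{theorem}[{\cite[Theorem 1.6]{NWY26}}]\label{T:NWY}
If $\inf_mQ_{m+1}/Q_m^{\tau}>0$ for some $\tau>1$, then $E_\bQ$ is HAW on $\RR^2$.
\end{theorem}

If $\bQ$ has bounded ratios, then $E_\bQ=E'$. Problem 1.5 of \cite{NWY26} asks for $\dimH E_\bQ$ in general. Its authors single out the open range
\begin{equation}\label{E:range}
Q_{m+1}/Q_m\to+\infty,\qquad \log Q_{m+1}/\log Q_m\to1,
\end{equation}
which they connect with \cite[Problem 1]{Sch26}.

We solve this problem for every sequence. Call a set $S$ of nonnegative integers \emph{sparse} if
\[
\sup_{T\in\NN}\#\big(S\cap[T,2T]\big)<+\infty,
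\]
or equivalently, if it is a finite union of lacunary sequences. Put $S(\bQ):=\{\lfloor\log Q_m\rfloor:m\ge0\}$.

\begin{theorem}\label{T:main}
For every sequence $\bQ$ the following holds.
\begin{enumerate}
\item If $S(\bQ)$ is sparse, then $E_\bQ$ is HAW on $\RR^2$, and so $\dimH E_\bQ=2$.
\item If $S(\bQ)$ is not sparse, then $\dimH E_\bQ=0$.
\end{enumerate}
\end{theorem}

Part (1) is a short deduction from Theorem \ref{T:NWY}. The substance of this paper is part (2), which shows that the winning range cannot be enlarged further and that no intermediate dimension occurs. When $\inf_mQ_{m+1}/Q_m>1$, sparseness means that there is a $k$ with $Q_{m+k}\ge Q_m^2$ for all $m$. In the range \eqref{E:range} we get a little more.

\begin{corollary}\label{C:packing}
If $\log Q_{m+1}/\log Q_m\to1$, then $E_\bQ$ is a countable union of sets of upper box dimension zero. In particular, it has packing dimension zero.
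\end{corollary}

This covers the sequences with $Q_{m+1}\asymp Q_m(\log Q_m)^\lambda$ proposed in \cite{NWY26}, for all $\lambda>0$. It also covers sequences as fast as $\log Q_m=2^{m/\log m}$. Such a result cannot come from a logarithmic rate in Littlewood's problem, since almost every pair satisfies $\liminf_q q(\log q)^\lambda\la qx\ra\la qy\ra>0$ once $\lambda>2$ \cite{Gal62}.

\subsection{Refined versions of Theorem \ref{T:main}}
The exceptional set in part (2) can be chosen independently of $\bQ$.

\begin{theorem}\label{T:uniform}
There is a set $\mathcal Z\subset\RR^2$ with $\dimH\mathcal Z=0$ such that, for every $(x,y)\notin\mathcal Z$ and every $\eta>0$, the set $\{j\in\NN:F_{2^j}(x,y)\ge\eta\}$ is sparse.
\end{theorem}

Thus a pair outside $\mathcal Z$ has $F_{2^j}\ge\eta$ for only $O(\log T)$ integers $j\le T$. Conversely, by Theorem \ref{T:main}(1), every sparse set is contained in such a set of scales for a winning set of pairs. All our upper bounds come from the following finite statement.

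\begin{theorem}\label{T:cover}
For all $\eta,\varepsilon\in(0,1)$ there is $N\in\NN$ with the following property. If $T\in\NN$ and $S$ is a set of $N$ integers in $[T,2T]$, then
\[
A(S,\eta):=\{(x,y)\in[0,1]^2:F_{2^j}(x,y)\ge\eta\text{ for all }j\in S\}
\]
can be covered by at most $2^{\varepsilon T}$ squares of side $2^{-2T}$.
\end{theorem}

For a single scale, \cite{Mir26} gives a power saving in the Lebesgue measure of this set. We do not obtain an explicit value of $N$. Nor do we decide whether $E_\bQ$ is empty in case (2); emptiness for even one $\bQ$ would imply Littlewood's conjecture.

\subsection{Relationship to homogeneous dynamics}\label{SS:dyn}
Let $\Gamma=\SL_3(\ZZ)$, and let $X_3=\SL_3(\RR)/\Gamma$ be the space of unimodular lattices. We put the denominator $q$ in the middle coordinate, and set
\[
a_s=\diag(2^s,2^{-2s},2^s),\qquad b_t=\diag(2^t,1,2^{-t}),\qquad
U_{x,y}=\begin{pmatrix}1&x&0\\0&1&0\\0&y&1\end{pmatrix}.
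\]
The inequality $F_{2^j}(x,y)\ge\eta$ confines the segment $\{b_ta_{j/2}U_{x,y}\ZZ^3:|t|\le j/2\}$ to a compact set; compare \cite{BFK25}. So we have to count $b$-orbit segments with several bounded $a$-translates.

Given a compact set $K\subset X_3$, fix a bounded map $g:K\to\SL_3(\RR)$ with $g(\Lambda)\ZZ^3=\Lambda$. If $b_r\Lambda\in K$ for all $r\in J=[s,t]$, we write
\begin{equation}\label{E:gamma}
g_r:=g(b_r\Lambda),\qquad \gamma_J=\gamma_{s,t}=\gamma_{s,t}(\Lambda):=g_t^{-1}b_{t-s}g_s\in\Gamma .
\end{equation}
This integer matrix records the orbit segment up to bounded distance.

\begin{theorem}\label{T:dyn}
Let $K\subset X_3$ be compact and $\varepsilon>0$, and let $R\in\NN$ be sufficiently large. Suppose that $d_1,\dots,d_R$ are real numbers of the same sign, and that
\[
|d_1|\ge R,\qquad |d_{i+1}|\ge R|d_i|\quad(1\le i<R),\qquad T\ge R|d_R|.
\]
Then $\gamma_{0,T}(\Lambda)$ takes at most $2^{\varepsilon T}$ values on the set of $\Lambda\in X_3$ such that
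\begin{equation}\label{E:adm}
b_t\Lambda,\ a_{d_1}b_t\Lambda,\ \dots,\ a_{d_R}b_t\Lambda\in K
\end{equation}
for all $t\in[0,T]$.
\end{theorem}

The arguments of \cite{EKL06}, and later ones such as \cite{Shi11,Usu24}, average over a two-dimensional part of the diagonal group and then apply measure rigidity. Here only finitely many parallel segments are controlled, and their spacing is arbitrary, so such averaging is not available. Our proof uses no classification of invariant measures. Since $E'\subseteq E_\bQ$, it also recovers the theorem $\dimH E'=0$.

\subsection{Organization of the paper and strategy of the proof}
Section \ref{S:prelim} collects preliminaries. In Section \ref{S:closing} we prove a closing lemma: if many orbit segments share a neutral direction, then a translate of one of them has a very short vector. Section \ref{S:entropy} contains two entropy estimates for porous sets.

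Theorem \ref{T:dyn} is proved in Section \ref{S:dyn}. If it fails, then the growth rate of the number of segments is positive and nearly constant at all lengths comparable to some $d=d_i$. Disjoint pieces of a random segment are then nearly independent. We compare the random lattice $\Lambda$ with $\Lambda'=a_db_{-3d}\Lambda$. The future of $\Lambda$ moves $\Lambda'$ along one root subgroup by an unpredictable amount $\xi$. In the Heisenberg group expanded by $b_t$, this acts as the shear $z\mapsto z+\xi y$. Bounded orbits form a porous set in the direction of $z$, and this forces $y$ to carry no entropy. The closing lemma then yields a short dual vector, which a simplex lemma excludes. In Section \ref{S:final} we deduce the Diophantine results.

Several ideas are borrowed. The use of the Heisenberg commutator, and of a diagonal element commuting with a root subgroup, comes from the high entropy method \cite{EK03,EKL06}. Section \ref{S:closing} is an escape from subvarieties in the spirit of \cite{EMO05,BG08}; it plays the part that the exclusion of exceptional returns plays in \cite{EKL06}. Lemma \ref{L:sum} is a variant of Hochman's theorem on entropy growth under convolution \cite{Hoc14,Hoc16}, with resampling as in \cite{Tao10}. Proposition \ref{P:proj} is related to the projection theorems of Orponen \cite{Orp21} and M.~Wu \cite{Wu25}. The simplex lemma is used as in \cite{PV05}. We prove all these statements in the form we need.

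\section{Preliminaries}\label{S:prelim}

Vectors and matrices carry the maximum norm, and $\lambda(\Lambda)$ is the length of a shortest nonzero vector of $\Lambda$. Implied constants may depend on $K$ and on the map $g$.

\subsection{Winning sets}
In the hyperplane absolute game on $\RR^2$ with parameter $\beta\in(0,1/3)$, Alice answers each of Bob's closed balls, of radius $\rho$ say, by removing a neighborhood of a line of radius at most $\beta\rho$. Bob then picks a ball of radius at least $\beta\rho$ in what is left. A set is HAW if, for every $\beta$, Alice can force the intersection of Bob's balls to meet it. We only use that HAW sets have full Hausdorff dimension, and that they are stable under supersets and countable intersections \cite{BFKRW12}.

\subsection{Orbit segments}
By \eqref{E:gamma}, we have $\gamma_{s,t}=\gamma_{r,t}\gamma_{s,r}$ and $\|\gamma_J^{\pm1}\|\ll2^{|J|}$. In particular, $\gamma_J$ takes $O(2^{9|J|})$ values. Objects attached to a second lattice $\tilde\Lambda$ are marked with a tilde. The \emph{displacement} of the pair at time $t$ is
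\[
k(t):=\tilde g_tg_t^{-1}.
\]
It is bounded, and its inverse is the displacement of the pair in the opposite order. We say that $U$ \emph{almost determines} $V$ if each value of $U$ is compatible with $O(1)$ values of $V$.

\begin{lemma}\label{L:disp}
Consider lattices whose $b$-orbits stay in $K$ during $[s,t]$.
\begin{enumerate}
\item If $\tilde\gamma_{s,t}=\gamma_{s,t}$, then $k_{ij}(t)=2^{(j-i)(t-s)}k_{ij}(s)$ for all $i,j$. Hence
\[
|k_{ij}(s)|+|k_{ji}(t)|\ll2^{-(j-i)(t-s)}\qquad(i<j).
\]
\item For every interval $J\subset[s,t]$, the matrix $\gamma_{s,t}$ almost determines $\gamma_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equality $\tilde\gamma_{s,t}=\gamma_{s,t}$ means that $k(t)=b_{t-s}k(s)b_{s-t}$, which gives (1). In that case the matrix $b_{r-s}k(s)b_{s-r}=\tilde g_r\tilde\gamma_{s,r}\gamma_{s,r}^{-1}g_r^{-1}$ is bounded for $r\in[s,t]$, because each entry is monotone in $r$. So $\tilde\gamma_{s,r}\gamma_{s,r}^{-1}$ lies in a fixed finite set. Applying this at both ends of $J$ gives (2).
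\end{proof}

Let $\mathsf w$ be the permutation matrix exchanging $e_1$ and $e_3$. The automorphisms $g\mapsto\mathsf wg\mathsf w$ and $g\mapsto g^\vee:=\mathsf w(g^\top)^{-1}\mathsf w$ preserve $\Gamma$, so they act on $X_3$ and transport all the objects above. The first one, \emph{time reversal}, sends $(a_s,b_t)$ to $(a_s,b_{-t})$. The second one sends $(a_s,b_t)$ to $(a_{-s},b_t)$, and $\Lambda^\vee=\mathsf w\Lambda^*$, where $\Lambda^*$ is the dual lattice. Minkowski's theorem in the plane orthogonal to a shortest vector of $\Lambda^*$ gives
\begin{equation}\label{E:transfer}
\lambda(\Lambda^\vee)\gg\lambda(\Lambda)^2.
\end{equation}

\subsection{Entropy}
All random variables take finitely many values. We write $H$, $I$ and $D$ for Shannon entropy, mutual information and Kullback--Leibler divergence, and use their chain rules freely; see \cite{CT06}. If $U$ almost determines $V$, then $H(V\mid U)=O(1)$. For probability measures $\mu,\pi$ and an event $\cE$, passing to the partition $\{\cE,\cE^c\}$ gives
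\begin{equation}\label{E:KL}
D(\mu\|\pi)\ge\mu(\cE)\log\frac1{\pi(\cE)}-1,\qquad\text{and}\qquad D(\mu\|\pi)\ge\pi(\cE)\ \text{ if }\mu(\cE)=0.
\end{equation}
For an integer $l$ we put $[x]_l:=2^{-l}\lfloor2^lx\rfloor$. An \emph{$l$-cell} is a half-open dyadic interval of length $2^{-l}$.

\subsection{Porosity}
A set $P\subset\RR$ is \emph{$\kappa$-porous on scales $[\rho_0,\rho_1]$} if every interval of length $\rho\in[\rho_0,\rho_1]$ contains an interval of length $\kappa\rho$ disjoint from $P$. Put
\[
u(x,y,z):=\begin{pmatrix}1&x&z\\0&1&y\\0&0&1\end{pmatrix},\qquad u(z):=u(0,0,z).
\]

\begin{lemma}\label{L:porous}
For every compact $K_1\subset X_3$ there are $\kappa,C>0$ such that, for all $\Lambda\in X_3$ and $L>0$, the set $\{z:b_tu(z)\Lambda\in K_1\text{ for all }t\in[0,L]\}$ is $\kappa$-porous on scales $[C2^{-2L},1/C]$.
\end{lemma}

\begin{proof}
Let $K_2=u([-1,1])K_1$. By Minkowski's theorem, any $\Delta\in X_3$ has nonzero vectors $v$ with $|v_2|,|v_3|$ arbitrarily small. If $v_3\ne0$, then some $u(z)$ makes the first coordinate vanish. If $v_3=0$, then some $b_t$ makes it small. So $b_{t_1}u(z_1)\Delta\notin K_2$ for some $(t_1,z_1)$. This condition is open in $\Delta$, and $(0,0)$ works for $\Delta\notin K_2$. By compactness, we may take $|t_1|,|z_1|\le M$ with $M$ independent of $\Delta$.

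Consider an interval with center $z_0$ and length $\rho\in[C2^{-2L},1/C]$. Define $t_0$ by $4^{t_0}\rho=2M+2$. If $C$ is large, then $M\le t_0\le L-M$. Take $(t_1,z_1)$ as above for $\Delta=b_{t_0}u(z_0)\Lambda$. Then $b_{t_0+t_1}u(z)\Lambda\notin K_1$ whenever $|z-z_0-4^{-t_0}z_1|\le4^{-t_0-M}$.
\end{proof}

\section{Neutral Directions and a Closing Lemma}\label{S:closing}

Let $\mathcal C=\{v\in\RR^3:|v_1|,|v_3|\le|v_2|\}$. We say that $\Lambda$ \emph{follows} a nonzero vector $\bv\in\RR^3$ on $[t,t+n]$ if $b_rg_t\bv\in\mathcal C$ for all $r\in[0,n]$. The vector $\tilde g_tg_t^{-1}e_2$ is the middle column of $k(t)$, and it has norm $\asymp1$. So for large $n$,
\begin{equation}\label{E:follow}
k_{12}(t),\,k_{32}(t)=O(2^{-2n})\quad\Longrightarrow\quad\tilde\Lambda\text{ follows }g_t^{-1}e_2\text{ on }[t,t+n].
\end{equation}

\begin{proposition}\label{P:closing}
There is an absolute constant $c_0\in(0,1)$ such that the following holds for all $s$ sufficiently large in terms of $K$ and $g$. Put $m=c_0s$ and $n=36s$. Cut $[-n,n]$ at the points $0,m,10m,11m,12m$ into six intervals $J$, and call the three of length $m$ \emph{short}. For each $J$ let $\pi_J$ be a probability measure on $\Gamma$, and let $\theta>0$. Let $\cL$ be a family of lattices whose $b$-orbits stay in $K$ during $[-n,n]$, such that:
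\begin{enumerate}
\item[(i)] all $\Lambda\in\cL$ follow the same vector on $[-n,n]$;
\item[(ii)] $\lambda(a_sb_{3s}\Lambda)>2^{-s}$ for all $\Lambda\in\cL$;
\item[(iii)] $\pi_J(\gamma_J(\Lambda))\le\theta$ for all $\Lambda\in\cL$ and all short $J$.
\end{enumerate}
Then the set $\{(\gamma_J(\Lambda))_J:\Lambda\in\cL\}$ has $\prod_J\pi_J$-measure $O\big((s^3\theta)^{1/27}\big)$.
\end{proposition}

\begin{proof}
By Fubini's theorem, we may assume that the matrices of the three long intervals are constant on $\cL$. Let $J_1,J_2,J_3$ be the short intervals, with left ends $t_1=0$, $t_2=10m$, $t_3=11m$. We must bound the measure $\rho$ of the set $\cE\subset\Gamma^3$ of triples $(\gamma_{J_1},\gamma_{J_2},\gamma_{J_3})$ coming from $\cL$.

\emph{Step 1: boxes.} Choose $\gamma_{i,l}$ with law $\pi_{J_i}$, independently for $1\le i\le3$ and $0\le l\le2$. Call this array a \emph{box} if all $27$ triples $(\gamma_{1,l_1},\gamma_{2,l_2},\gamma_{3,l_3})$ lie in $\cE$. Three applications of Jensen's inequality show that we get a box with probability at least $\rho^{27}$.

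Put $\epsilon_{i,l}=\gamma_{i,0}^{-1}\gamma_{i,l}$. In a box we have $\|\epsilon_{i,l}^{\pm1}\|\ll2^{2m}$. Call a box \emph{degenerate} if, for some $i$, either $\epsilon_{i,1}=\id$, or $\epsilon_{i,1}$ has irreducible characteristic polynomial and commutes with $\epsilon_{i,2}$.

In the latter case $\epsilon_{i,2}$ is a unit of the cubic field $\QQ[\epsilon_{i,1}]$, and the logarithms of the moduli of its conjugates are $O(m)$. There are $O(m^3)$ such units, uniformly in the field. Indeed, if the logarithm vectors of two units lie in one unit cube, then their ratio is a root of one of boundedly many monic integer cubics. By (iii), we therefore get a degenerate box with probability $O(m^3\theta)$. It remains to show that every box is degenerate. Suppose that some box is not.

\emph{Step 2: approximate eigenvectors.} Write $A\lesssim B$ if $\|A\|\le2^{Cm}B$ for large $s$, where $C$ is an absolute constant independent of $c_0$. Let $\bv$ be the image under $\gamma_{-n,0}$ of the vector in (i), scaled to have norm $1$. Every lattice in $\cL$ satisfies $b_tg_0\bv\in\mathcal C$ for $|t|\le n$. Hence
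\begin{equation}\label{E:neutral}
g_0\bv=\alpha e_2+O(2^{-n})\ \text{ with }|\alpha|\asymp1,\qquad \gamma_{0,n}\bv=O(1).
\end{equation}

Let $\Lambda\in\cL$ have the triple $(\gamma_{1,0},\gamma_{2,0},\gamma_{3,0})$. Using its bases $g_t$, define
\[
\delta_{i,l}:=b_{-t_i}g_{t_i}\epsilon_{i,l}g_{t_i}^{-1}b_{t_i}=g_0\gamma_{0,t_i}^{-1}\epsilon_{i,l}\gamma_{0,t_i}g_0^{-1}.
\]
These matrices preserve $\Lambda$, they are $\lesssim1$, and $\delta_{i,0}=\id$. If $\tilde\Lambda\in\cL$ has the triple with indices $l_1,l_2,l_3$, then
\[
g_n\tilde\gamma_{0,n}=b_n\,\delta_{3,l_3}\delta_{2,l_2}\delta_{1,l_1}\,g_0 .
\]
Apply both sides to $\bv$, use \eqref{E:neutral}, and look at the first coordinate. This gives
\[
(\delta_{3,l_3}\delta_{2,l_2}\delta_{1,l_1})_{12}\lesssim2^{-n}.
\]
In particular, $(\delta_{i,l})_{12}\lesssim2^{-n}$ for all $i,l$. Expanding $(\delta_{3,l}\delta_{i,l'})_{12}$, we find $(\delta_{3,l})_{13}(\delta_{i,l'})_{32}\lesssim2^{-n}$ for $i=1,2$. So one of the following holds:
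\begin{enumerate}
\item[(A)] $(\delta_{3,l})_{12},(\delta_{3,l})_{13}\lesssim2^{-n/2}$ for $l=1,2$;
\item[(B)] $(\delta_{i,l})_{12},(\delta_{i,l})_{32}\lesssim2^{-n/2}$ for $i,l\in\{1,2\}$.
\end{enumerate}

\emph{Step 3: approximate kernels.} Let $e$ be a coordinate vector. Suppose that $\delta=\delta_{i,1}$ and $\delta'=\delta_{i,2}$ both send $e$ to within distance $\lesssim2^{-n/2}$ of $\RR e$. We claim that there is a matrix $N_i\ne0$ with
\begin{equation}\label{E:N}
N_i\Lambda\subset\Lambda,\qquad\|b_{t_i}N_ib_{-t_i}\|\ll2^{4m},\qquad N_ie\lesssim2^{-n/6}.
\end{equation}

If $\delta\delta'\ne\delta'\delta$, take $N_i=\delta\delta'-\delta'\delta$. Otherwise, by nondegeneracy, $\delta\ne\id$ and its characteristic polynomial is a product of irreducible monic integer polynomials $f$ of degree at most $2$. No $f(\delta)$ is zero, because $\delta$ is not scalar and $\QQ^3$ is not a vector space over a quadratic field. Choose $\chi\in\RR$ with $\delta e-\chi e\lesssim2^{-n/2}$. By the Cayley--Hamilton theorem, $\prod f(\chi)\lesssim2^{-n/2}$. There are at most three factors, so one of them has $f(\chi)\lesssim2^{-n/6}$. Then $N_i=f(\delta)$ satisfies \eqref{E:N}.

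If the hypothesis holds for the transposes of $\delta,\delta'$ instead, the same argument gives \eqref{E:N} with $N_i^\top e$ in place of $N_ie$.

\emph{Step 4: a short vector.} We show that there is a nonzero $v\in\Lambda$ with
\begin{equation}\label{E:v}
v\lesssim1,\qquad v_1\lesssim2^{-n/6}=2^{-6s}.
\end{equation}
In case (A), Step 3 gives $N_3$ with $N_3^\top e_1\lesssim2^{-n/6}$, and we take a nonzero column of $N_3g_0$.

In case (B), Step 3 gives $N_i$ with $N_ie_2\lesssim2^{-n/6}$ for $i=1,2$. The lattice $\Lambda^*$ has a basis whose image under $b_{-t_i}$ is bounded. Applying $N_i^\top$ to a suitable vector of this basis, we get a nonzero $w^{(i)}\in\Lambda^*$ with
\[
\|b_{-t_i}w^{(i)}\|\ll2^{4m},\qquad w^{(i)}_2\lesssim2^{-6s}.
\]
If $w^{(1)}$ and $w^{(2)}$ were proportional, the shorter one, $w$, would satisfy these bounds for both values of $i$. For small $c_0$ this gives $\|b_{-5m}w\|\ll2^{-m}$, which is impossible since $b_{5m}\Lambda\in K$. So $v=w^{(1)}\times w^{(2)}$ is a nonzero vector of $\Lambda$, and it satisfies \eqref{E:v}.

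Finally, \eqref{E:v} gives $a_sb_{3s}v=(2^{4s}v_1,2^{-2s}v_2,2^{-2s}v_3)\lesssim2^{-2s}$. For small $c_0$ this contradicts (ii).
\end{proof}

\section{Entropy Estimates}\label{S:entropy}

\subsection{Sums inside a porous set}
A random step of positive entropy that starts in a porous set cannot be nearly independent of each of its two ends.

\begin{lemma}\label{L:sum}
Given $\kappa,\beta\in(0,1)$ and $C\ge1$, there is $\varepsilon_0>0$ such that the following holds for all large $n\in\NN$. Let $A,B,V$ be real random variables with
\[
|V|\le1,\qquad|B-A-V|\le C2^{-n},\qquad H([V]_n)\ge\beta n.
\]
Suppose that $A$ takes its values in a set $P$ which is $\kappa$-porous on scales $[C2^{-n},1]$. Then
\[
I(A;V)+I(B;V)\ge\varepsilon_0n.
\]
\end{lemma}

\begin{proof}
Choose integers $r_0\ge8/\beta$, $N\ge12\cdot2^{r_0}/(\kappa\beta)$ and $r\ge r_0$ with $2^r\ge2N$. Choose $p\in(0,1)$ so small that any distribution on $2^{r_0}$ points with at most two masses $\ge p$ has entropy at most $2$.

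Let $\mu$ be the law of $V$. Say that an $l$-cell \emph{branches} if it contains two non-adjacent $(l+r_0)$-cells, each of relative $\mu$-measure at least $p$. Let $q_l$ be the total measure of the branching $l$-cells. Then $H([V]_{l+r_0}\mid[V]_l)\le2+r_0q_l$. Summing over $0\le l<n$, we get
\begin{equation}\label{E:branch}
\sum_{0\le l<n}q_l\ge\tfrac34\beta n-O(1).
\end{equation}

Let $A_0$ have the law of $A$. For $i=1,\dots,N$ in turn, sample $(B_i,V_i)$ from the law of $(B,V)$ given $A=A_{i-1}$, and then $(A_i,V_i')$ from the law of $(A,V)$ given $B=B_i$. All $V_i$ and $V_i'$ have law $\mu$, and
\begin{equation}\label{E:chain}
A_N\in P,\qquad\Big|A_N-A_0-\sum_{i}(V_i-V'_i)\Big|\le2NC2^{-n}.
\end{equation}
The vector $\mathbf V=(V_1,V_1',\dots,V_N,V_N')$ satisfies $H(\mathbf V\mid A_0)\ge NH(V\mid A)+NH(V\mid B)$. Let $D_l$ be the divergence of the law of $[\mathbf V]_l$ given $A_0$ from the corresponding discretization of $\mu^{\otimes2N}$, averaged over $A_0$. Then $D_l$ is nondecreasing in $l$, and
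\begin{equation}\label{E:Dl}
0\le D_l\le2NH(V)-H(\mathbf V\mid A_0)\le N\big(I(A;V)+I(B;V)\big).
\end{equation}

Fix $l$ with $\log N\le l\le n-\log(2NC)$. With probability at least $q_l-\beta/2$, at least $\beta N/2$ of the variables $V_1,\dots,V_N$ lie in branching $l$-cells. Fix a value of $(A_0,[\mathbf V]_l)$ for which this happens. For each such $V_i$, choose two $(l+r)$-cells in its $l$-cell, of relative measure at least $p2^{-r}$, whose left ends differ by at least $2^{-l-r_0}$. For each other coordinate of $\mathbf V$, choose one $(l+r)$-cell of relative measure at least $2^{-r}$.

Now move these $V_i$, one at a time, from the left cell to the right cell. This gives a list of candidate values for $[\mathbf V]_{l+r}$. Under the conditioned product measure, each has probability at least $\rho:=(p2^{-r})^{2N}$. Along the list, the number
\[
A_0+\sum_i\big([V_i]_{l+r}-[V'_i]_{l+r}\big)
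\]
increases in steps smaller than $2^{-l}$. Its total increase is between $6\cdot2^{-l}/\kappa$ and $1$. By porosity, for one of the candidates this number is at distance more than $2\cdot2^{-l}$ from $P$. Since $2N2^{-l-r}+2NC2^{-n}\le2\cdot2^{-l}$, that candidate has true conditional probability zero, by \eqref{E:chain}.

The chain rule and \eqref{E:KL} now give $D_{l+r}-D_l\ge\rho(q_l-\beta/2)$. Summing over $l$ and using \eqref{E:branch} and \eqref{E:Dl}, we obtain the lemma with $\varepsilon_0=\rho\beta/(5rN)$.
\end{proof}

\subsection{Porous projections have small fibers}
The next statement concerns a sequence of random variables depending on an integer $L\to+\infty$.

\begin{proposition}\label{P:proj}
Fix $\kappa,C>0$. Let $\cH,\xi,Y,Z$ be random variables with $\xi\in\RR$ and $Y,Z\in[0,1)$, and put $W=Z+\xi Y$. Assume that:
\begin{enumerate}
\item[(a)] $I(\xi;Y,Z\mid\cH)=o(L)$;
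\item[(b)] for each fixed $\eta\in(0,1)$, we have $\PP(|\xi-\hat\xi|\le2^{-t-\eta L})\to0$ for every choice of integers $t\in[0,L]$ and of functions $\hat\xi$ of $(\cH,Y,Z,[\xi]_t)$;
\item[(c)] $W$ lies in a set which depends only on $(\cH,\xi)$ and is $\kappa$-porous on scales $[C2^{-L},1]$.
\end{enumerate}
Then $H([Y]_L\mid\cH,\xi,[W]_L)=o(L)$.
\end{proposition}

\begin{proof}
Suppose that this entropy is at least $\beta L$ along a subsequence, where $\beta>0$. Fix a large integer $M$ and put $n=\lfloor L/M\rfloor$. For $r\in\{0,n,\dots,(M-1)n\}$ let
\begin{align*}
h_r&=H\big([Y]_{r+n}\mid\cH,\xi,[Y]_r,[W]_{L-n}\big),\\
i_r&=I\big([Y]_{r+n};[W]_L\mid\cH,\xi,[Y]_r,[W]_{L-n}\big).
\end{align*}
We have $h_r\le n$, and the chain rule gives $\sum h_r\ge\beta L-M$ and $\sum i_r\le n$. So at least $\beta M/3$ values of $r$ have $h_r\ge\beta n/2$, and one of these has $i_r\le3n/(\beta M)$. Fix this $r$.

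Put $t=L-n-r$, $W_0=Z+[\xi]_tY$ and $\cD=(\cH,[\xi]_t,[Y]_r,[W_0]_{L-n})$. Define $\xi',Y',Z'\in[0,1)$ by
\[
\xi'=2^t(\xi-[\xi]_t),\qquad Y'=2^r(Y-[Y]_r),\qquad Z'=2^{L-n}(W_0-[W_0]_{L-n}).
\]
Then
\begin{equation}\label{E:rescale}
W=[W_0]_{L-n}+(\xi-[\xi]_t)[Y]_r+2^{n-L}(Z'+\xi'Y').
\end{equation}
So $(\cD,\xi)$ and $(\cH,\xi,[Y]_r,[W]_{L-n})$ almost determine each other. Given these, $[W]_L$ and $[Z'+\xi'Y']_n$ also almost determine each other. Hence
\begin{equation}\label{E:local}
\begin{gathered}
H([Y']_n\mid\cD,\xi)\ge\beta n/2-O(1),\\
I\big([Y']_n;[Z'+\xi'Y']_n\mid\cD,\xi\big)\le3n/(\beta M)+O(1).
\end{gathered}
\end{equation}

Let $\xi_1,\xi_2$ be conditionally independent copies of $\xi$ given $(\cH,Y,Z,[\xi]_t)$. By (a),
\[
I(\xi_2;Y,Z\mid\cD,\xi_1)\le I(\xi;Y,Z\mid\cD)\le I(\xi;Y,Z\mid\cH)=o(n),
\]
and likewise with the indices exchanged. So \eqref{E:local} remains true for each $\xi_j$, with errors $o(n)$, when we condition on $\cD^+=(\cD,\xi_1,\xi_2)$. Put $A=[Z'+\xi_1'Y']_n$ and $B=[Z'+\xi_2'Y']_n$, and consider the conditional law given a value of $\cD^+$. The following hold.
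\begin{itemize}
\item $H([Y']_n)\ge\beta n/4$ for a set of values of probability at least $\beta/4-o(1)$.
\item $I(A;[Y']_n)+I(B;[Y']_n)\le35n/(\beta^2M)$ outside a set of values of probability at most $\beta/5$, by Markov's inequality.
\item $|\xi_1'-\xi_2'|\ge2^{-\beta n/8}$ with probability $1-o(1)$, by (b).
\end{itemize}

Fix a value of $\cD^+$ with all three properties, and put $V=(\xi_2'-\xi_1')[Y']_n$. Then $H([V]_n)\ge\beta n/9$ and $|B-A-V|\le2\cdot2^{-n}$. By (c) and \eqref{E:rescale}, the values of $A$ form a set which is $\kappa/2$-porous on scales $[C'2^{-n},1]$, where $C'=C'(\kappa,C)$. Lemma \ref{L:sum} gives $\varepsilon_0\le35/(\beta^2M)$, with $\varepsilon_0$ independent of $M$. This is false for large $M$.
\end{proof}

\section{Bounded Translates and Proof of Theorem \ref{T:dyn}}\label{S:dyn}

Suppose that Theorem \ref{T:dyn} fails for some $K$ and $\varepsilon$ along a sequence $R\to+\infty$. All asymptotic notation refers to this sequence, and implied constants may also depend on $\varepsilon$. Passing to a subsequence, and applying $\Lambda\mapsto\Lambda^\vee$ if necessary, we assume that the $d_i$ are positive.

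\subsection{The choice of $d$ and a random lattice}
Call $\Lambda$ \emph{admissible} on $J$ if \eqref{E:adm} holds for all $t\in J$. For $0\le n\le T$, let $2^{f(n)}$ be the number of values of $\gamma_{0,n}$ on the lattices admissible on $[0,n]$. The function $f$ is subadditive, and $0\le f(n)\le9n+O(1)$. Hence
\begin{equation}\label{E:mono}
f(n')/n'\le f(n)/n+O(n/n')\qquad(1\le n\le n'\le T).
\end{equation}
Since $f(T)>\varepsilon T$, the numbers $\phi_i=f(d_i)/d_i$ lie in $[\varepsilon/2,10]$. The differences $\phi_i-\phi_{i+3}$ for $i=1,4,7,\dots$ telescope, so one of them is at most $O(1/R)$. For this $i$ put
\[
h=\phi_i,\qquad s_0=d_{i+1},\qquad d=d_{i+2},\qquad\omega=R^{-1/2}d.
\]
Comparing $n$ with $d_i$ and with $d_{i+3}$ in \eqref{E:mono}, we get
\begin{equation}\label{E:regular}
f(n)=\big(h+O(R^{-1/2})\big)n\qquad(R^{-1/2}s_0\le n\le40d).
\end{equation}
Since $\omega\ge R^{1/2}s_0$, it follows that $f(n)=hn+O(\omega)$ for all $0\le n\le40d$.

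For each of the $2^{f(40d)}$ possible values of $\gamma_{-20d,20d}$, choose one lattice admissible on $[-20d,20d]$ with that value. From now on $\Lambda$ is uniformly distributed on this finite set. For an interval $J\subset[-20d,20d]$ we have $H(\gamma_J)\le f(|J|)$, with equality for the whole interval. Applying this to $J$ and to the two complementary intervals gives
\begin{equation}\label{E:indep}
H(\gamma_J)=h|J|+O(\omega),\qquad\text{and hence}\qquad I(\gamma_{r,s};\gamma_{s,t})=O(\omega)\quad(r\le s\le t).
\end{equation}

The next lemma says that the neutral direction of $\Lambda$ cannot be predicted from one side.

\begin{lemma}\label{L:unpred}
Let $n\ge\omega$ and $[t-n,t+n]\subset[-20d,20d]$. Let $\cA$ be an event and $\cF$ a random variable. Suppose that any two lattices in $\cA$ with the same value of $\cF$ satisfy $k_{12}(t),k_{32}(t)=O(2^{-2n})$. Then, both for $J=[t,t+n]$ and for $J=[t-n,t]$,
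\[
\PP(\cA)\ll\frac{\omega+I(\gamma_J;\cF)}{n}.
\]
\end{lemma}

\begin{proof}
By time reversal it suffices to treat $J=[t,t+n]$. Let $\cM(n)$ be the maximum, over $\bv\neq0$, of the number of values of $\gamma_{0,n}$ on the lattices that are admissible and follow $\bv$ on $[0,n]$. If $\Lambda$ follows $\bv$ on $[0,n+n']$, then it follows $\gamma_{0,n}\bv$ on $[n,n+n']$. So $\cM$ is submultiplicative.

Apply Proposition \ref{P:closing} with $s=s_0$. On an interval of length $\ell$ use the uniform measure on the $2^{f(\ell)}$ possible matrices, and take $\theta=2^{-f(c_0s_0)}$. Condition (ii) holds because $a_{s_0}b_{3s_0}\Lambda\in K$ for admissible $\Lambda$. In view of \eqref{E:regular}, we get
\[
\log\cM(72s_0)\le72hs_0-hc_0s_0/27+o(s_0).
\]
Since $\omega/s_0\to+\infty$, submultiplicativity gives $\cM(n)\le2^{(h-\beta)n}$ for $n\ge\omega$, where $\beta=\varepsilon c_0/4000$.

By \eqref{E:follow}, the lattices in $\cA$ with a given value of $\cF$ follow a common vector on $J$. Therefore
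\[
H(\gamma_J\mid\cF)\le1+\PP(\cA)(h-\beta)n+(1-\PP(\cA))f(n)\le hn-\beta n\PP(\cA)+O(\omega).
\]
Comparing this with \eqref{E:indep} proves the lemma.
\end{proof}

\subsection{A simplex lemma for the intermediate translates}
Admissibility says nothing about most of the translates $a_s\Lambda$ with $0<s<d$. We show that they rarely go far into the cusp.

\begin{lemma}\label{L:simplex}
Let $n_0=R^{-1/8}d$. With probability $1-o(1)$, we have $\lambda(a_sb_t\Lambda)\ge2^{-5n_0}$ for all $0\le s\le d$ and $|t|\le4d$.
\end{lemma}

\begin{proof}
Write $n=n_0$, and suppose that the inequality fails for some $s,t$. After moving $t$ to the nearest multiple of $n$, we have a nonzero $v\in b_t\Lambda$ with $|v_1|,|v_3|\le2^{-s-4n}$ and $|v_2|\le2^{2s-4n}$. Since $b_t\Lambda\in K$, we have $|v_2|\gg1$. Let $r$ be the least multiple of $n$ with $|v_2|\le2^r$. Then $0\le r\le2s-3n$, so
\begin{equation}\label{E:short}
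2^{r-n}<|v_2|\le2^r,\qquad|v_1|,|v_3|\le2^{-r/2-5n}.
\end{equation}
There are $O(R^{1/4})$ pairs $(t,r)$. For a fixed pair, let $\cA$ be the event that $b_t\Lambda$ contains a vector $v$ satisfying \eqref{E:short}, and choose one such $v$ for each lattice in $\cA$. It suffices to prove that $\PP(\cA)\ll\omega/n=R^{-3/8}$. To simplify the notation, take $t=0$.

Put $\tau=3r/2+n$, and consider the lattices in $\cA$ with a given value of $(\gamma_{-\tau,0},\gamma_{0,\tau})$. By Lemma \ref{L:disp}, their displacements at time $0$ have off-diagonal entries $O(2^{-\tau})$. Let $g_*$ be the basis $g_0$ of one of them. All the vectors $g_*g_0^{-1}v$ lie in $g_*\ZZ^3$, and their coordinates are $O(2^{-r/2-n})$, $O(2^r)$ and $O(2^{-r/2-n})$. The determinant of any three is an integer of size $O(2^{-2n})$, so it vanishes. Thus all the vectors $g_0^{-1}v$ are orthogonal to a single unit vector $\mathbf w$.

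Put $w=(g_0^\top)^{-1}\mathbf w$. Then $\|w\|\asymp1$ and $w\cdot v=0$, so $w_2=O(2^{-\tau-3n})$ by \eqref{E:short}. For two of our lattices we have $w=k(0)^\top\tilde w$. The middle coordinate of this identity gives
\begin{equation}\label{E:line}
k_{12}(0)\tilde w_1+k_{32}(0)\tilde w_3=O(2^{-\tau-3n}).
\end{equation}

Consider the part of $\cA$ where $|w_1|\ge|w_3|$, so that $|w_1|\gg1$. Let $\cF=(\gamma_{-\tau,0},\gamma_{0,\tau},\gamma_{-\tau-2n,0})$. Two lattices in this part with the same $\cF$ have $k_{32}(0)=O(2^{-\tau-2n})$, and then $k_{12}(0)=O(2^{-\tau-2n})$ by \eqref{E:line}. So $k_{12}(\tau),k_{32}(\tau)=O(2^{-2n})$. Moreover, $\gamma_{-\tau-2n,\tau}$ almost determines $\cF$, so $I(\gamma_{\tau,\tau+n};\cF)=O(\omega)$ by \eqref{E:indep}. By Lemma \ref{L:unpred}, this part of $\cA$ has probability $O(\omega/n)$. The other part is treated in the same way, with time reversed.
\end{proof}

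\subsection{The translated orbit and the choice of $L$}
Put
\[
c=a_db_{-3d}=\diag(2^{-2d},2^{-2d},2^{4d}),\qquad\Lambda'=c\Lambda .
\]
Then $b_t\Lambda'\in K$ for $|t|\le17d$. Let $g'_t,\gamma'_J,k'(t)$ be the objects attached to $\Lambda'$, and put
\[
\bar\gamma_J=(\gamma_J,\gamma'_J),\qquad\sigma_t=(g_t')^{-1}cg_t\in\Gamma.
\]
Conjugation by $c$ multiplies the entries $13$ and $23$ by $2^{-6d}$, multiplies the entries $31$ and $32$ by $2^{6d}$, and fixes the others. Also $ck(t)c^{-1}=\tilde g'_t\tilde\sigma_t\sigma_t^{-1}(g'_t)^{-1}$. In particular,
\begin{equation}\label{E:conj}
\tilde\sigma_t=\sigma_t\quad\Longrightarrow\quad k'(t)=ck(t)c^{-1}.
\end{equation}
If two lattices have the same $\gamma_{t-6d,t}$, then $ck(t)c^{-1}$ is bounded by Lemma \ref{L:disp}. So $\gamma_{t-6d,t}$ almost determines $\sigma_t$. Since $\gamma'_{s,t}=\sigma_t\gamma_{s,t}\sigma_s^{-1}$, it follows that
\begin{equation}\label{E:causal}
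\gamma_{s-6d,t}\ \text{ almost determines }\ (\bar\gamma_{s,t},\sigma_t).
\end{equation}

We now find a scale at which the pairs $\bar\gamma_J$ are also nearly independent. Let $M\to+\infty$ be an integer with $M^{2M^2+3}\le R^{1/10}$. For $1\le p\le M^2+1$, cut $[0,d]$ into intervals of length $\ell_p=dM^{-2p}$, and let $\Sigma_p\in[0,19d]$ be the sum of $H(\bar\gamma_J)$ over them. For some $p\le M^2$ we have $\Sigma_{p+1}-\Sigma_p\le19d/M^2$. So one of the intervals $J_0=[t_*,t_*+\ell_p]$ satisfies
\[
\sum_JH(\bar\gamma_J)-H(\bar\gamma_{J_0})\le19\ell_p/M^2,
\]
where $J$ runs over its subintervals of length $\ell_{p+1}$. Put $L=\lfloor\ell_p/M\rfloor$. Then $L\ge R^{-1/10}d$, and
\[
L=o(d),\qquad\omega,\ n_0,\ \ell_{p+1}=o(L).
\]

For any bounded number of non-overlapping intervals $J_1,\dots,J_q\subset J_0$, we have
\begin{equation}\label{E:joint}
H(\bar\gamma_{J_1},\dots,\bar\gamma_{J_q})=\sum_iH(\bar\gamma_{J_i})+o(L).
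\end{equation}
Indeed, adding intervals can only increase the deficit, so we may assume that the $J_i$ partition $J_0$. Moving their ends to multiples of $\ell_{p+1}$ changes each entropy by $o(L)$. After that, both sides lie between $H(\bar\gamma_{J_0})$ and $\sum_JH(\bar\gamma_J)$.

Let $\zeta$ record the entries of $g_{t_*}$ and $g'_{t_*}$ to precision $2^{-2L}$, so that $H(\zeta)=O(L)$. For $0\le j\le M/2$ put
\[
t_j=t_*+2jL,\qquad\mathcal P_j=\bar\gamma_{t_*,t_j},\qquad\mathcal Q_j=\gamma_{t_*-6d,t_j}.
\]
By Lemma \ref{L:disp}(2),
\begin{align*}
I(\zeta;\bar\gamma_{t_j,t_{j+1}}\mid\mathcal P_j)&=H(\zeta\mid\mathcal P_j)-H(\zeta\mid\mathcal P_{j+1})+O(1),\\
I(\zeta;\gamma_{t_j,t_{j+1}}\mid\mathcal Q_j)&=H(\zeta\mid\mathcal Q_j)-H(\zeta\mid\mathcal Q_{j+1})+O(1).
\end{align*}
The sums over $j\le M/2-1$ are $O(L)$, so for some such $j$ both quantities are $o(L)$.

We shift the origin of time so that $t_j=0$ for this $j$. The shift is at most $d$. Hence \eqref{E:indep} and Lemma \ref{L:unpred} remain available in $[-19d,19d]$, and Lemma \ref{L:simplex} for $|t|\le3d$. Put
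\[
\cG=(\mathcal P_j,\zeta),\qquad\Theta=(\cG,\sigma_0).
\]
By \eqref{E:causal}, $(\mathcal Q_j,\zeta)$ almost determines $\Theta$. So \eqref{E:joint}, \eqref{E:indep} and the choice of $j$ give
\begin{equation}\label{E:past}
I(\bar\gamma_{0,2L};\cG)=o(L),\qquad I(\gamma_{0,2L};\Theta)=o(L).
\end{equation}

\subsection{The shear}
Write $\approx$ for equality up to $O(2^{-2L})$. Two lattices with the same $\cG$ have $k(t_*)\approx k'(t_*)\approx\id$. By Lemma \ref{L:disp}, each of $k(0)$ and $k'(0)$ is then $\approx$ a bounded upper unipotent matrix.

For each value of $\cG$, fix one lattice with that value, and let $g_*,g'_*$ be its bases $g_0,g_0'$. We can then define bounded real random variables $\xi,x,y,z$ with
\begin{equation}\label{E:coord}
\xi\approx(g_0g_*^{-1})_{12},\qquad g_0'\approx u(\xi,0,0)\,u(x,y,z)\,g_*'.
\end{equation}
For two lattices with the same $\cG$ we have
\begin{equation}\label{E:diff}
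k_{12}(0)\approx\tilde\xi-\xi,\qquad k'_{23}(0)\approx\tilde y-y.
\end{equation}
So $(\cG,\gamma_{0,t})$ determines $\xi$ up to $O(2^{-t})$, for $0\le t\le2L$.

If the two lattices have the same $\Theta$, then \eqref{E:conj} gives the entries of $k'(0)$ above the diagonal, and we find $k'(0)\approx u(\tilde\xi-\xi,0,0)$. By \eqref{E:coord}, this means that $(\tilde x,\tilde y,\tilde z)\approx(x,y,z)$. After changing the four variables by $O(2^{-2L})$, we may therefore assume that
\begin{equation}\label{E:meas}
\xi\text{ is a function of }(\cG,\gamma_{0,2L}),\qquad(x,y,z)\text{ is a function of }\Theta.
\end{equation}

\begin{lemma}\label{L:y}
Let $\cF=(\cG,\gamma_{0,2L},\gamma'_{0,L})$. Then $H([y]_{2L}\mid\cF)=o(L)$.
\end{lemma}

\begin{proof}
Put $x_0=[x]_L$, $y_0=[y]_L$, $z_1=z-(x-x_0)y_0$ and $z_0=[z_1]_L$. Define
\[
\cH=(\cG,x_0,y_0,z_0),\qquad Y=2^L(y-y_0),\qquad Z=2^L(z_1-z_0),\qquad W=Z+\xi Y.
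\]
Multiplying out in \eqref{E:coord}, we get
\begin{equation}\label{E:shear}
g'_0\approx u(x-x_0,y-y_0,0)\,u(2^{-L}W)\,g_{**},\qquad g_{**}:=u(\xi,0,0)u(x_0,y_0,z_0)g'_*.
\end{equation}
Here $g_{**}$ is bounded and depends only on $(\cH,\xi)$. We check the hypotheses of Proposition \ref{P:proj}.

(a) The triple $(\cH,Y,Z)$ is a function of $\Theta$. So $I(\xi;Y,Z\mid\cH)\le I(\gamma_{0,2L};\Theta\mid\cG)=o(L)$, by \eqref{E:meas} and \eqref{E:past}.

(b) Put $n=\eta L/2$, $\cA=\{|\xi-\hat\xi|\le2^{-t-2n}\}$ and $\cF'=(\Theta,\gamma_{0,t},[\xi]_t)$. Two lattices in $\cA$ with the same $\cF'$ have the same $\hat\xi$. By \eqref{E:diff} and Lemma \ref{L:disp}, they satisfy $k_{12}(t),k_{32}(t)=O(2^{-2n})$. Since $(\cG,\gamma_{0,t})$ almost determines $[\xi]_t$, we have
\[
I(\gamma_{t,t+n};\cF')\le I(\gamma_{t,t+n};\gamma_{0,t})+I(\gamma_{0,2L};\Theta)+O(1)=o(L).
\]
So $\PP(\cA)\to0$ by Lemma \ref{L:unpred}.

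(c) Conjugate \eqref{E:shear} by $b_t$, where $0\le t\le L$. Both the factor $u(x-x_0,y-y_0,0)$ and the error factor $\id+O(2^{-2L})$ remain bounded. Since $b_t\Lambda'\in K$, the lattices $b_tu(2^{-L}W)g_{**}\ZZ^3$ lie in a compact set independent of $R$. Now apply Lemma \ref{L:porous}.

Thus $H([Y]_L\mid\cH,\xi,[W]_L)=o(L)$. As $[y]_{2L}=y_0+2^{-L}[Y]_L$, it remains to show that $\cF$ almost determines $(\cH,\xi,[W]_L)$. Two lattices with the same $\cF$ have the same $\xi$. By Lemma \ref{L:disp}, they also satisfy $k'(0)=\id+O(2^{-L})$ and $k'_{13}(0)\approx0$. The first relation fixes $(x,y,z)$ up to $O(2^{-L})$, so $\cF$ almost determines $\cH$. If the two values of $\cH$ agree as well, then \eqref{E:shear} gives $k'_{13}(0)\approx2^{-L}(\tilde W-W)$. So $\tilde W-W=O(2^{-L})$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{T:dyn}}
We apply Proposition \ref{P:closing} a second time, now to the lattices $(\Lambda')^\vee$. Take $s=L/150$ and $m=c_0s$. Translate the six intervals $J$ of that proposition so that they partition $[L,L+72s]\subset[L,3L/2]$. Put
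\[
\cF^+=\big(\cF,[y]_{2L},(\gamma_J)_J\big).
\]
Let $\pi_J$ be the conditional law of $\gamma'_J$ given $\gamma_J$; it is determined by $\cF^+$. We identify $\gamma_J'$ with the corresponding matrix $(\gamma'_J)^\vee$ of $(\Lambda')^\vee$. The divergence of the law of $(\gamma'_J)_J$ given $\cF^+$ from $\prod_J\pi_J$ has average
\[
\mathsf D=\sum_JH(\gamma_J'\mid\gamma_J)-H\big((\gamma'_J)_J\mid\cF^+\big).
\]

We claim that $\mathsf D=o(L)$. By Lemma \ref{L:y}, we may drop $[y]_{2L}$ from $\cF^+$ at a cost of $o(L)$. What is left is a function of
\[
\cF^\circ=\big(\cG,\bar\gamma_{0,L},(\gamma_J)_J,\bar\gamma_{L+72s,2L}\big).
\]
Consider the eight variables $\bar\gamma_{0,L}$, $(\bar\gamma_J)_J$ and $\bar\gamma_{L+72s,2L}$. By \eqref{E:joint} and \eqref{E:past}, their joint entropy given $\cG$ is the sum of their entropies, up to $o(L)$. Hence
\[
H\big((\gamma'_J)_J\mid\cF^\circ\big)\ge\sum_J\big(H(\bar\gamma_J)-H(\gamma_J)\big)-o(L),
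\]
which proves the claim. Define $\theta$ by $\log(1/\theta)=\sqrt{(\mathsf D+1)L}$. Then
\begin{equation}\label{E:theta}
\log(1/\theta)=o(L),\qquad\mathsf D+\log L=o\big(\log(1/\theta)\big).
\end{equation}
We verify the three conditions of Proposition \ref{P:closing}.

(i) Two lattices with the same $\cF^+$ have $k'_{21}(0)\approx0$, and $k'_{23}(0)\approx0$ by \eqref{E:diff}. So the entries $21$ and $23$ of $k'(L)$ are $O(2^{-L})$. Exchanging the two lattices, we see that the same holds for $k'(L)^{-1}$. Thus the entries $12$ and $32$ of $k'(L)^\vee$ are $O(2^{-L})$. By \eqref{E:follow}, all the lattices $(\Lambda')^\vee$ with a given value of $\cF^+$ follow a common vector on $[L,3L/2]$.

(ii) After our translation, this condition concerns the lattice $a_sb_t(\Lambda')^\vee=(a_{d-s}b_{t-3d}\Lambda)^\vee$ with $t=L+39s$. By Lemma \ref{L:simplex} and \eqref{E:transfer}, its shortest vector has length $\gg2^{-10n_0}$ with probability $1-o(1)$. This suffices, because $n_0=o(s)$.

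(iii) Let $J=[t-m,t]$ be short, and let $\cA=\{\pi_J(\gamma'_J)>\theta\}$. Let $U$ equal $\gamma'_J$ on $\cA$, and a dummy symbol elsewhere. Then $H(U\mid\gamma_J)\le\log(1+1/\theta)=o(L)$. Put $t'=t-6d$ and $\cF'=(\gamma_{t',t},\sigma_t,U)$. Since $\gamma_{t',t}$ almost determines $\gamma_J$ and $\sigma_t$, we have $H(\cF'\mid\gamma_{t',t})=o(L)$. So $I(\gamma_{t'-m/2,t'};\cF')=o(L)$ by \eqref{E:indep}. For two lattices in $\cA$ with the same $\cF'$, Lemma \ref{L:disp} and \eqref{E:conj} give
\[
k_{12}(t')=O(2^{-6d}),\qquad k_{32}(t')=2^{6d}k_{32}(t)=k'_{32}(t)=O(2^{-m}).
\]
Lemma \ref{L:unpred}, applied at time $t'$ with $n=m/2$, shows that $\PP(\cA)=o(1)$.

So (ii) and (iii) hold on an event $\mathcal B$ of probability $1-o(1)$. For each value of $\cF^+$, Proposition \ref{P:closing} shows that the tuples $(\gamma'_J)_J$ occurring on $\mathcal B$ form a set of $\prod_J\pi_J$-measure $O((L^3\theta)^{1/27})$. Applying \eqref{E:KL} and averaging over $\cF^+$, we get
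\[
\mathsf D\ge\frac{\PP(\mathcal B)}{27}\log\frac1\theta-O(\log L).
\]
This contradicts \eqref{E:theta}, and Theorem \ref{T:dyn} is proved. \qed

\section{Proof of Theorem \ref{T:main} and Related Results}\label{S:final}

We first show that any large set of scales contains a configuration as in Theorem \ref{T:dyn}.

\begin{lemma}\label{L:extract}
Let $R\ge2$ be an integer and $N=2(2R)^{2R+8}$. Every set $S$ of $N$ integers in $[T,2T]$ contains $j_0,\dots,j_R$ such that the numbers $d_i=(j_i-j_0)/2$, $1\le i\le R$, have the same sign and satisfy
\[
|d_1|\ge R,\qquad|d_{i+1}|\ge R|d_i|,\qquad|d_R|\le T/R^2.
\]
\end{lemma}

\begin{proof}
Cut the convex hull of $S$ into $2R$ equal parts, keep a part containing the most points, and repeat. This gives sets $S=S_0\supset\dots\supset S_{2R+8}$, each with at least two elements, such that $\diam S_{l+1}\le\diam S_l/(2R)$. Pick $j_0$ in the last set. In each $S_l$ pick a point at distance at least $\frac12\diam S_l$ from $j_0$. These distances lie in $[1,T]$, and each is at least $R$ times the next. Take $R+4$ of the points on the same side of $j_0$, and discard the two nearest and the two farthest.
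\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cover}]
The set $K=\{\Lambda\in X_3:\lambda(\Lambda)\ge\sqrt\eta\}$ is compact by Mahler's criterion. We have
\begin{equation}\label{E:dani}
F_{2^j}(x,y)\ge\eta\quad\Longrightarrow\quad b_ta_{j/2}U_{x,y}\ZZ^3\in K\ \text{ for }|t|\le j/2.
\end{equation}
Indeed, the vectors of this lattice are $(2^{j/2+t}(p+qx),\,2^{-j}q,\,2^{j/2-t}(r+qy))$ with $p,q,r\in\ZZ$. A nonzero one of norm less than $\sqrt\eta$ would have $0<|q|<2^j$ and $2^j\la qx\ra\la qy\ra<\eta$.

Let $R$ be large, and take $N$, $j_0$ and the $d_i$ from Lemma \ref{L:extract}; note that $T\ge R^3$. To $(x,y)\in A(S,\eta)$ attach $\Lambda=a_{j_0/2}U_{x,y}\ZZ^3$. By \eqref{E:dani}, $\Lambda$ satisfies \eqref{E:adm} for $|t|\le j_0/2-|d_R|$. This interval has length between $R|d_R|$ and $2T$. Apply Theorem \ref{T:dyn} on it with $\varepsilon/4$, and use the trivial bound on the two remaining intervals of length $|d_R|$. It follows that $\gamma_{-j_0/2,j_0/2}$ takes $O(2^{\varepsilon T/2+18T/R^2})$ values.

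Split the points having a given value into $O(1)$ classes, so that $\|k(\pm j_0/2)-\id\|\le\eta$ for any two points $(x,y),(\tilde x,\tilde y)$ in one class. Put $Q=2^{j_0}$. We claim that two such points are within $Q^{-2}$ of each other modulo $\ZZ^2$. By Lemma \ref{L:disp}, the matrix
\[
k=b_{j_0/2}k(-j_0/2)b_{-j_0/2}=b_{-j_0/2}k(j_0/2)b_{j_0/2}
\]
maps $\Lambda$ onto $\tilde\Lambda$ and satisfies $|(k-\id)_{il}|\le\eta Q^{-|i-l|/2}$. So $\hat k=a_{-j_0/2}ka_{j_0/2}$ maps $U_{x,y}\ZZ^3$ onto $U_{\tilde x,\tilde y}\ZZ^3$, and entrywise
\[
|\hat k-\id|\le\eta\begin{pmatrix}1&Q^{-2}&Q^{-1}\\Q&1&Q\\Q^{-1}&Q^{-2}&1\end{pmatrix}.
\]

Since $e_1\in U_{x,y}\ZZ^3$, we have $\hat ke_1=(p+q\tilde x,q,r+q\tilde y)$ for some integers $p,q,r$. Here $|q|\le Q$ and $\la q\tilde y\ra\le\eta/Q$. If $q\ne0$, then $F_Q(\tilde x,\tilde y)\le\eta/2$, which is false. So $\hat ke_1$ is an integer vector within $\eta<1$ of $e_1$, and therefore $\hat ke_1=e_1$. In the same way $\hat ke_3=e_3$. As $\det\hat k=1$, we get $\hat k=U_{x',y'}$ with $|x'|,|y'|\le Q^{-2}$. This proves the claim.

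Each class is thus covered by $O(1)$ squares of side $2^{-2T}$. For large $R$, the total number of squares is at most $2^{\varepsilon T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:uniform}]
For $\eta\in(0,1)$, let $\mathcal Z_\eta$ be the set of $(x,y)\in[0,1]^2$ for which $\{j:F_{2^j}(x,y)\ge\eta\}$ is not sparse. Given $\varepsilon\in(0,1)$, take $N$ from Theorem \ref{T:cover}. For every $T_0$, the set $\mathcal Z_\eta$ is covered by the sets $A(S,\eta)$ with $T\ge T_0$, $S\subset[T,2T]$ and $\#S=N$. For each $T$ there are at most $(T+1)^N$ choices of $S$, and
\[
\sum_{T\ge T_0}(T+1)^N2^{\varepsilon T}(2^{-2T})^\varepsilon\to0\qquad(T_0\to+\infty).
\]
Hence $\dimH\mathcal Z_\eta\le\varepsilon$ for every $\varepsilon$. Take $\mathcal Z=\ZZ^2+\bigcup_{l\ge2}\mathcal Z_{1/l}$.
\end{proof}

To pass between arbitrary and dyadic scales, we use the obvious inequality
\begin{equation}\label{E:round}
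F_{Q}\ge\tfrac12F_{Q'}\qquad(1\le Q\le Q'\le2Q).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:main}]
(1) Let $j_1<j_2<\cdots$ be the positive elements of $S(\bQ)$. By sparseness, there is $N$ with $j_{i+N}>2j_i$ for all $i$. So the numbers $Q'_i=2^{j_i+1}$ satisfy $Q'_{i+N}\ge(Q'_i)^2$. As in \cite[Section 6]{NWY26}, we split the indices into residue classes modulo $N$. Theorem \ref{T:NWY} applies to each class, so $E_{\bQ'}$ is an intersection of $N$ HAW sets. For large $m$, each $Q_m$ lies in some interval $[Q'_i/2,Q'_i]$. Hence $E_{\bQ'}\subseteq E_\bQ$ by \eqref{E:round}, and $E_\bQ$ is HAW.

(2) Let $(x,y)\in E_\bQ$. By \eqref{E:round}, there is $\eta>0$ such that $F_{2^j}(x,y)\ge\eta$ for all but finitely many $j\in S(\bQ)$. This set of $j$ is not sparse, so $E_\bQ\subseteq\mathcal Z$. Now apply Theorem \ref{T:uniform}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:packing}]
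The gaps of $S(\bQ)$ that meet $[T,2T]$ have length $o(T)$, so $\#(S(\bQ)\cap[T,2T])\to+\infty$. Fix $\eta\in(0,1)$ and $m_0$, and consider the set of $(x,y)\in[0,1]^2$ with $F_{Q_m}(x,y)\ge2\eta$ for all $m\ge m_0$. By \eqref{E:round} and Theorem \ref{T:cover}, for each $\varepsilon$ and \emph{all} large $T$, this set is covered by $2^{\varepsilon T}$ squares of side $2^{-2T}$. So it has upper box dimension zero. Countably many translates of such sets make up $E_\bQ$.
\end{proof}

\begin{remark}
Let $\mathcal C$ be one of the curves or lines in \cite[Theorems 1.7 and 1.8(1)]{NWY26}. Those theorems give the conclusion of Theorem \ref{T:NWY} on $\mathcal C$, so the proof of part (1) applies there too. Hence $E_\bQ\cap\mathcal C$ is absolutely winning on $\mathcal C$ if $S(\bQ)$ is sparse, and has Hausdorff dimension zero otherwise.
\end{remark}

\end{document}
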